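\documentclass[a4paper, 11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\newcommand{\rk}{\operatorname{rk}}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\CC{\mathbb C}
\def\m{\mathfrak m}
\def\g{\mathfrak g}
\def\h{\mathfrak h}

\begin{document}

\title[On the rank of a periodic resolution of a complete intersection]{On the rank of a periodic resolution of a complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification} : Primary 13D02. Secondary 13D22, 15A75, 57K31.}

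\begin{abstract}
We study the rank of a $\ZZ/2$-graded free differential module over a regular local ring of dimension $n$, when its homology is the residue field or any complete intersection of finite length. We prove that the rank is always larger than $3^{n/2}$ and that, in characteristic zero, it can be as small as $3^{n/2+O(\sqrt n)}$. Thus for these modules the correct base in the total rank inequality is $\sqrt 3$, rather than $2$. Moreover we identify the least rank with the dimension of the homology of a general cubic form in an exterior algebra, and we determine the exponential growth rate of the least rank of the cup homology of a three-manifold with given first Betti number.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $(R,\m,k)$ be a regular local ring of dimension $n$. An old problem in commutative algebra, with counterparts in the theory of group actions and in that of vector bundles on projective space, asks how large a free object over $R$ has to be in order to have nonzero homology of finite length.

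For free resolutions the Koszul complex is the smallest: the total rank is at least $2^n$, by the work of Walker and VandeBogert \cite{w,vw}. Avramov, Buchweitz and Iyengar conjectured the same inequality for differential modules with a free flag \cite{abi}. Iyengar and Walker found counterexamples, with homology in two consecutive degrees \cite{iw} (for characteristic two see \cite{v}).

One can instead keep the homology in a single degree, as for a resolution, and weaken the grading to a $\ZZ/2$-grading, with no flag. This is the setting of matrix factorizations, and also the one reached by passing to minimal models of differential modules \cite{be}.

\begin{defi}
\label{def}
A {\it differential module} over $R$ is a finitely generated free module $D=D_0\oplus D_1$ with an endomorphism $\partial$ such that $\partial D_0\subseteq D_1$, $\partial D_1\subseteq D_0$ and $\partial^2=0$. Its homology is $H(D)=H_0(D)\oplus H_1(D)$ and its rank is $\rk D=\rk D_0+\rk D_1$. We say that $D$ is a {\it periodic resolution} of a module $M$ if $H_0(D)\cong M$ and $H_1(D)=0$.
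\end{defi}

Banks and VandeBogert \cite{bv} studied differential modules as deformations of the free resolution of their homology, and observed that the rank can drop under such a deformation. Indeed for $n=3$ the residue field has a periodic resolution of rank $6$. So the bound $2^n$ fails even for $M=k$, and one is left with the question of what replaces it. We are not aware of any earlier lower bound of exponential size.

Our first result gives one, and shows that its base is optimal. Set
$$\lambda(n)=\begin{cases} 2\cdot 3^{(n-1)/2} & \hbox{if $n$ is odd}\\ 4\cdot 3^{(n-2)/2} & \hbox{if $n$ is even,}\end{cases}$$
so that $\lambda(n)>3^{n/2}$.

\begin{bthm}
\label{main}
Let $(R,\m,k)$ be a regular local ring of dimension $n\ge 1$ and let $I$ be an ideal generated by a system of parameters, for example $I=\m$. Then every periodic resolution $D$ of $R/I$ satisfies
\begin{equation}
\label{low}
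\rk D\ge \lambda(n).
\end{equation}
Moreover, if $k$ has characteristic zero, then $R/I$ has a periodic resolution $D$ with
\begin{equation}
\label{up}
\rk D\le \left(\tfrac43\right)^{\sqrt n}\,3^{n/2},
\end{equation}
and one with $\rk D=\lambda(n)$ when $n\in\{1,2,3,4,6,8,10,14\}$.

In particular, in characteristic zero, the $n$-th root of the least rank tends to $\sqrt 3$.
\end{bthm}

The inequality \eqref{low} extends to all reduced quotients of $R$, with the codimension in place of $n$. On the other hand it is false if nothing is assumed on the homology (see Remarks \ref{fin}).

In fact we can say exactly what the least rank is, in terms of exterior algebra.

\begin{defi}
\label{defh}
Let $K$ be a field and let $\theta\in\Lambda K^n$ be a sum of forms of odd degree. Then $\theta^2=0$, and we denote by $h(\theta)$ the dimension of the homology of left multiplication by $\theta$ on $\Lambda K^n$. For $p$ zero or a prime, $h_p(n)$ is the value of $h$ on the cubic form whose coefficients are independent variables over the prime field of characteristic $p$.
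\end{defi}

\begin{bthm}
\label{main2}
Let $R$ and $I$ be as in Theorem \ref{main} and let $p$ be the characteristic of $k$. Then every periodic resolution of $R/I$ has rank at least $h_p(n)$. If $k$ is infinite, there is one of rank $h_p(n)$.
\end{bthm}

The point of Theorem \ref{main2} is that no $\ZZ$-grading is assumed. A periodic resolution is described by an inhomogeneous element $\theta_3+\theta_5+\theta_7+\ldots$ of an exterior algebra, and each of its terms can produce cancellations. Euler characteristics control a single term, but give nothing for the sum. We will show in Lemma \ref{rigid} that, once $\theta_3$ is general, the other terms produce no cancellation at all.

The numbers $h_p(n)$ have been met before. They are the subject of conjectures of Moreno-Soc\'ias and Snellman \cite{ms} (see also \cite{ln}), and $h_0(n)$ counts the ground states of the supersymmetric SYK model \cite{fgms}. They also arise in topology. Let $Y$ be a closed oriented three-manifold with $b_1(Y)\ge1$ and let $\mu_Y\in\Lambda^3H_1(Y,\QQ)$ be its triple cup product. The rank of the {\it cup homology} of $Y$, introduced by Mark \cite{m}, is
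$$h(Y)=\tfrac12\, h(\mu_Y)$$
(for its relation with Floer homology see \cite[\S 35]{km}). Mark proved that $\frac12\lambda(b_1(Y))\le h(Y)\le 2^{b_1(Y)-1}$. It turns out that his lower bound has the right exponential order.

\begin{bthm}
\label{main3}
Let $n\ge1$. The least value of $h(Y)$, among closed oriented three-manifolds $Y$ with $b_1(Y)=n$, is $\frac12h_0(n)$. It lies between $\frac12\lambda(n)$ and $\frac12(\frac43)^{\sqrt n}3^{n/2}$.
\end{bthm}

Two of our ingredients are not new. The Euler characteristic count for a homogeneous cubic (Lemma \ref{euler}) is in \cite{m,fgms}. The computation for the cubic form of a Lie algebra (Proposition \ref{lie}) belongs to Kostant's theory of the cubic Dirac operator \cite{k}; see also Hivert \cite{hi} and, for the unitary group, Chen \cite{c}. We prove both in the form that we need, and Theorem \ref{main3} is a direct consequence of them. The main new steps are Lemma \ref{rigid} and its application to Theorems \ref{main} and \ref{main2}.

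Our results fall short of a complete answer in three respects. We determine the exponential rate of $h_0(n)$ but not, in general, its value. We prove \eqref{up} only in characteristic zero. And we do not know whether \eqref{low} holds for periodic resolutions of arbitrary modules of finite length.

All rings of coefficients are commutative and Noetherian, and products in exterior algebras are written by juxtaposition.

\section{Minimal differential modules}
\label{min}

We collect two standard facts (compare \cite{abi,be}). Definition \ref{def} makes sense over any local ring.

\begin{lemma}
\label{split}
Let $(A,\mathfrak n,K)$ be a local ring and let $D$ be a differential module over $A$. Then there is a decomposition of differential modules $D=D'\oplus D''$ such that $D''$ is contractible and $\partial D'\subseteq\mathfrak nD'$. In particular
$$H(D')\cong H(D) \ \hbox{ and } \ \rk D'=\dim_KH(D\otimes K).$$
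\end{lemma}
\begin{proof}
Suppose that $\partial D\not\subseteq\mathfrak nD$. Then there are $i\in\{0,1\}$, an element $v\in D_i$ and a linear form $\alpha$ on $D$ such that $\alpha(D_i)=0$ and $\alpha(\partial v)=1$. The map
$$w\mapsto\alpha(w)\partial v+\alpha(\partial w)v$$
preserves the grading, commutes with $\partial$ and is a projection onto the contractible differential module $Av\oplus A\partial v$. We conclude by applying induction on the rank to its kernel.
\end{proof}

\begin{lemma}
\label{base}
Let $(R,\m,k)$ be a regular local ring and let $\varphi:D\to D'$ be a morphism of differential modules that induces an isomorphism in homology. Then $H(D\otimes k)\cong H(D'\otimes k)$.
\end{lemma}
\begin{proof}
Let $C$ be the cone of $\varphi$, so that $H(C)=0$. Let $x_1,\ldots,x_n$ be a regular system of parameters and set $C^{(i)}=C/(x_1,\ldots,x_i)C$. Since $C$ is free, the sequences
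$$0\to C^{(i-1)}\xrightarrow{\ x_i\ }C^{(i-1)}\to C^{(i)}\to0$$
are exact. By induction they give $H(C^{(i)})=0$ for every $i$. As $C^{(n)}$ is the cone of $\varphi\otimes k$, the lemma follows.
\end{proof}

\section{Periodic resolutions of complete intersections}
\label{kos}

In this section we describe all periodic resolutions of a complete intersection. This is an explicit instance of the deformation theory of \cite{be,bv}, for which a direct argument is available.

\begin{notation}
\label{nk}
Let $R$ be a regular local ring of dimension $n$ and let $I=(f_1,\ldots,f_n)$, where $f_1,\ldots,f_n$ is a system of parameters. Let $e_1,\ldots,e_n$ be the standard basis of $R^n$ and set
$$f=f_1e_1+\ldots+f_ne_n,\quad P=\Lambda R^n,\quad P_i=\Lambda^{n-i}R^n.$$
We give $P_i$ the parity of $i$. For $\theta\in\Lambda^3R^n\oplus\Lambda^5R^n\oplus\ldots$ we denote by $P(\theta)$ the differential module $P$, with differential given by left multiplication by $f+\theta$.
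\end{notation}

Thus $P(0)$ is the Koszul complex, which is exact at $P_i$ for $i\ge1$, and $fP_1=IP_0$.

\begin{prop}
\label{class}
With Notation \ref{nk} we have:
\begin{itemize}
\item [(i)] $P(\theta)$ is a periodic resolution of $R/I$ for every $\theta$. More precisely, the inclusion of $P_0$ induces an isomorphism $P_0/IP_0\cong H(P(\theta))$.
\item [(ii)] For every periodic resolution $D$ of $R/I$ there are an element $\theta$ and a morphism $\varphi:P(\theta)\to D$ that induces an isomorphism in homology.
\end{itemize}
\end{prop}
\begin{proof}
Let $\delta$ be the differential of $P(\theta)$. Let $w=w_0+\ldots+w_i$ with $w_j\in P_j$ and $i\ge1$. Multiplication by $\theta$ lowers the index by at least $3$, hence the component of $\delta w$ in $P_{i-1}$ is $fw_i$. If this is zero, then $w_i=fw'$ for some $w'\in P_{i+1}$, and
\begin{equation}
\label{red}
w-\delta w'\in P_0\oplus\ldots\oplus P_{i-1}.
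\end{equation}
Repeated use of \eqref{red} shows that every cycle is homologous to an element of $P_0$. It also shows that, if $\delta w\in P_0$, then $w$ differs by a boundary from an element of $P_0\oplus P_1$, whence $\delta w\in IP_0$. Since $\delta P_0=0$ and $\delta P_1=IP_0$, this proves (i).

To see (ii), define $\varphi$ on $P_0\cong R$ by sending a generator to a cycle in $D_0$ whose class generates $H_0(D)$. Let $1\le i\le n$. Assume that we have chosen forms $\theta_j\in\Lambda^jR^n$, for $j$ odd with $3\le j<i$, and a parity preserving map $\varphi$ on $P_0\oplus\ldots\oplus P_{i-1}$, on which
\begin{equation}
\label{comm}
\partial\varphi=\varphi\delta',
\end{equation}
where $\delta'$ is multiplication by $f+\sum_{j<i}\theta_j$. For $w\in P_i$ the element $\varphi(\delta'w)$ is defined, and it is a cycle by \eqref{comm}.

If $i$ is even this cycle lies in $D_1$, hence it is a boundary. If $i=1$ it lies in $I\varphi(P_0)$ and again it is a boundary. In these cases we set $\theta_i=0$.

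Let now $i\ge3$ be odd. The map $P_0\to H_0(D)$ is surjective, $P_i$ is free, and multiplication identifies $\Lambda^iR^n$ with ${\rm Hom}_R(P_i,P_0)$. Therefore there is $\theta_i\in\Lambda^iR^n$ such that $\varphi(\delta'w+\theta_iw)$ is a boundary for every $w\in P_i$. Note that $\theta_iP_j=0$ for $j<i$, so that adding $\theta_i$ does not affect \eqref{comm}.

In all cases, using a basis of $P_i$, we can extend $\varphi$ to $P_i$ so that $\partial\varphi(w)=\varphi(\delta'w+\theta_iw)$. After $n$ steps we obtain a morphism $\varphi:P(\theta)\to D$. By (i) and by the choice of $\varphi$ on $P_0$, it induces an isomorphism in homology.
\end{proof}

\section{Cubic forms}
\label{cub}

Let $K$ be a field of characteristic $p$ and let $\Lambda=\Lambda K^n$. If $\eta\in\Lambda^3$, the homology of multiplication by $\eta$ is graded. Its part of degree $j$ has dimension
$$h^j(\eta)=\binom nj-r_j(\eta)-r_{j-3}(\eta),$$
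where $r_j(\eta)$ is the rank of $\eta:\Lambda^j\to\Lambda^{j+3}$. The rank of a matrix is unchanged by field extensions and cannot increase under specialization. Hence
\begin{equation}
\label{semi}
h(\eta)\ge h_p(n) \ \hbox{ for every } \eta\in\Lambda^3,
\end{equation}
and equality holds on a nonempty Zariski open subset of the affine space of cubic forms.

\begin{defi}
We say that $\eta\in\Lambda^3$ is {\it general} if $h(\eta)=h_p(n)$.
\end{defi}

General cubic forms exist as soon as $K$ is infinite.

The following bound is the one in \cite{m,fgms}.

\begin{lemma}
\label{euler}
For every $n\ge1$ and every $p$ we have $h_p(n)\ge\lambda(n)$.
\end{lemma}
\begin{proof}
Let $\eta$ be a cubic form. Then $(\Lambda,\eta)$ is the direct sum of the three complexes
$$0\to\Lambda^j\to\Lambda^{j+3}\to\Lambda^{j+6}\to\ldots,\qquad j=0,1,2.$$
Up to sign, their Euler characteristics are
$$\chi_j=\sum_{i\equiv j\ ({\rm mod}\ 3)}(-1)^i\binom ni=\frac13\sum_{\zeta^3=1}\zeta^{-j}(1-\zeta)^n=\frac23\,3^{n/2}\cos\Big(\frac{n\pi}6+\frac{2j\pi}3\Big).$$
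The absolute values of the three cosines are, in some order, $1,\frac12,\frac12$ if $n$ is even and $0,\frac{\sqrt3}2,\frac{\sqrt3}2$ if $n$ is odd. Therefore $h(\eta)\ge|\chi_0|+|\chi_1|+|\chi_2|=\lambda(n)$.
\end{proof}

\section{A rigidity lemma}
\label{rig}

Adding terms of higher degree to a cubic form destroys the decomposition used in Lemma \ref{euler}, and it can decrease the homology. For instance, if $n=5$, then $h(0)=32$ while $h(e_1e_2e_3e_4e_5)=30$. We now show that this does not happen for a general cubic. The idea is to regard a form of degree at least $5$ as a cubic form with nilpotent coefficients, lying in the even part of the exterior algebra.

\begin{lemma}
\label{rigid}
Let $K$ be a field and let $\Lambda=\Lambda K^n$. Let $\eta\in\Lambda^3$ be general and let $\beta\in\Lambda^5\oplus\Lambda^7\oplus\ldots$ be arbitrary. Then
$$h(\eta+\beta)=h(\eta).$$
\end{lemma}
\begin{proof}
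Let $c_1,\ldots,c_s$ be the monomial basis of $\Lambda^3$. We can write
$$\beta=\omega_1c_1+\ldots+\omega_sc_s \ \hbox{ with } \omega_i\in\Lambda^2\oplus\Lambda^4\oplus\ldots.$$
The $\omega_i$ are central and nilpotent in $\Lambda$. Let $A$ be the localization of $K[t_1,\ldots,t_s]$ at the ideal $(t_1,\ldots,t_s)$ and let $L$ be its field of fractions. Consider the differential module $C=A\otimes_K\Lambda$ over $A$, with differential given by left multiplication by
$$\eta_t=\eta+t_1c_1+\ldots+t_sc_s.$$

We first claim that
\begin{equation}
\label{free}
H(C) \hbox{ is a free $A$-module of rank } h(\eta).
\end{equation}
Write $C=C'\oplus C''$ as in Lemma \ref{split}, so that $\rk C'=h(\eta)$. The coefficients of $\eta_t$ are algebraically independent over the prime field and $\eta$ is general, whence
$$\dim_LH(C'\otimes L)=\dim_LH(C\otimes L)=h(\eta_t)=h(\eta)=\rk C'.$$
This forces the differential of $C'$ to be zero, and \eqref{free} follows.

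Now let $B=A\otimes_K\Lambda^{\rm ev}$, where $\Lambda^{\rm ev}$ is the even part of $\Lambda$. Then $B$ is a commutative ring, finite over $A$. The ideal $J\subset B$ generated by the forms of positive even degree is nilpotent and $B/J=A$. Hence $B$ is local of dimension $s$, with residue field $K$. The differential of $C$ is $B$-linear, so that both $C$ and $H(C)$ are finite $B$-modules. Set
$$y_i=t_i-\omega_i\in B,\qquad 1\le i\le s.$$

Our second claim is the following. If $N$ is a nonzero finite $B$-module that is free over $A$, then
\begin{equation}
\label{mult}
y_1,\ldots,y_s \hbox{ is a regular sequence on $N$ and } \dim_KN/(y_1,\ldots,y_s)N=\rk_AN.
\end{equation}
Indeed $t_1,\ldots,t_s$ is a regular sequence on $N$, so $N$ is a Cohen--Macaulay $B$-module of dimension $s$. Since $y_i\equiv t_i$ modulo $J$, the $y_i$ form a system of parameters for $N$. Hence they are a regular sequence on $N$ by \cite[Thm.~2.1.2]{bh}.

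For a finite $B$-module $N'$ let $\chi(y,N')$ and $\chi(t,N')$ be the Euler characteristics of the Koszul complexes of $N'$ on the $y_i$ and on the $t_i$. Both are additive on exact sequences. They agree on each $J^aN/J^{a+1}N$, because there $y_i$ acts as $t_i$. Since $J$ is nilpotent they agree on $N$. Both sequences are regular on $N$, so we get
$$\dim_KN/(y_1,\ldots,y_s)N=\chi(y,N)=\chi(t,N)=\dim_KN/(t_1,\ldots,t_s)N=\rk_AN.$$
This proves \eqref{mult}.

Note that $h(\eta)>0$ by Lemma \ref{euler}. Thus, by \eqref{free}, we can apply \eqref{mult} to both $C$ and $H(C)$. Setting $C^{(i)}=C/(y_1,\ldots,y_i)C$, the first application gives exact sequences
\begin{equation}
\label{seq}
0\to C^{(i-1)}\xrightarrow{\ y_i\ }C^{(i-1)}\to C^{(i)}\to0,
\end{equation}
compatible with the differentials. We deduce, by induction on $i$, that
\begin{equation}
\label{quot}
H(C^{(i)})\cong H(C)/(y_1,\ldots,y_i)H(C)
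\end{equation}
as $B$-modules. In fact, if \eqref{quot} holds for $i-1$, then $y_i$ is injective on $H(C^{(i-1)})$ by \eqref{mult}. Hence the connecting maps in the homology sequence of \eqref{seq} are zero, and this gives \eqref{quot} for $i$.

Combining \eqref{free}, \eqref{mult} and \eqref{quot} we find that
$$\dim_KH(C^{(s)})=h(\eta).$$
Finally, as the $\omega_i$ are nilpotent, the substitution $t_i\mapsto\omega_i$ is defined on $A$. It identifies $C^{(s)}$ with $\Lambda$ and sends $\eta_t$ to $\eta+\beta$. Therefore $\dim_KH(C^{(s)})=h(\eta+\beta)$.
\end{proof}

It follows that \eqref{semi} remains true for inhomogeneous elements.

\begin{prop}
\label{odd}
Let $K$ be a field of characteristic $p$ and let $\theta\in\Lambda^3K^n\oplus\Lambda^5K^n\oplus\ldots$. Then $h(\theta)\ge h_p(n)$.
\end{prop}
\begin{proof}
Write $\theta=\theta_3+\beta$, where $\theta_3$ is the component of degree $3$. Let $u_1,\ldots,u_s$ be variables and let $\eta=u_1c_1+\ldots+u_sc_s$, a general cubic form over $K(u_1,\ldots,u_s)$. The matrix of multiplication by $\theta$ is a specialization of the matrix of multiplication by $\eta+\beta$. For any odd element, $h$ is $2^n$ minus twice the rank of its matrix. Hence Lemma \ref{rigid}, applied over $K(u_1,\ldots,u_s)$, gives
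$$h(\theta)\ge h(\eta+\beta)=h(\eta)=h_p(n).$$
\end{proof}

\section{The cubic form of a compact Lie algebra}
\label{car}

Cubic forms with small homology are provided by Lie theory. The computation below is known (see \cite{k,hi,c}), and we include it in order to keep the paper self-contained.

Let $\mathfrak k$ be the Lie algebra of a compact group of dimension $n$ and rank $r$, and let $\g$ be its complexification. Fix an invariant scalar product on $\mathfrak k$ and an orthonormal basis $x_1,\ldots,x_n$. The real numbers $\kappa_{ijl}=([x_i,x_j],x_l)$ are skew-symmetric in $i,j,l$, and
$$\eta_{\mathfrak k}=\frac16\sum_{i,j,l}\kappa_{ijl}\,x_ix_jx_l\in\Lambda^3\g$$
is invariant under $\g$.

\begin{prop}
\label{lie}
We have $h(\eta_{\mathfrak k})=2^r\,3^{(n-r)/2}$.
\end{prop}
\begin{proof}
Give $\Lambda\g$ the Hermitian product for which the monomials in the $x_i$ are orthonormal. Let $\varepsilon_i$ be left multiplication by $x_i$ and let $\iota_i$ be its adjoint, so that
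\begin{equation}
\label{cliff}
\iota_i\varepsilon_j=\delta_{ij}-\varepsilon_j\iota_i.
\end{equation}
Multiplication by $\eta_{\mathfrak k}$ and its adjoint are
$$Q=\frac16\sum\kappa_{ijl}\,\varepsilon_i\varepsilon_j\varepsilon_l,\qquad Q^*=\frac16\sum\kappa_{ijl}\,\iota_l\iota_j\iota_i,$$
where all sums are over all the indices that appear. Since $Q^2=0$, the homology of $Q$ is isomorphic to the kernel of $\Delta=QQ^*+Q^*Q$. Set
$$X=\sum\kappa_{ijl}\kappa_{iuv}\,\varepsilon_u\varepsilon_v\iota_l\iota_j,\qquad Z=\sum\kappa_{ijl}\kappa_{ijv}\,\varepsilon_v\iota_l,\qquad\gamma=\frac16\sum\kappa_{ijl}^2.$$
In $Q^*Q$ we move the $\iota$'s to the right by means of \eqref{cliff}. This produces $1,9,18,6$ terms with respectively $0,1,2,3$ Kronecker symbols. By skew-symmetry, terms with the same number of symbols give the same sum, and we obtain
$$\Delta=\frac14X-\frac12Z+\gamma.$$

On the other hand $x_i$ acts on $\Lambda\g$ by $L_i=\sum_{j,u}\kappa_{iju}\,\varepsilon_u\iota_j$. Using \eqref{cliff} again, the Casimir operator is
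$$\Omega=-\sum_iL_i^2=Z+\sum\kappa_{iju}\kappa_{ilv}\,\varepsilon_u\varepsilon_v\iota_j\iota_l.$$
The Jacobi identity reads
$$\sum_i(\kappa_{iju}\kappa_{ilv}-\kappa_{ilu}\kappa_{ijv})=\sum_i\kappa_{ijl}\kappa_{iuv}.$$
Skew-symmetrizing in $j$ and $l$ we get $\Omega=Z-\frac12X$, that is
\begin{equation}
\label{cas}
\Delta=\gamma-\frac12\Omega.
\end{equation}

Let $\h\subset\g$ be the complexified Lie algebra of a maximal torus and choose a system of positive roots. There are $N=\frac{n-r}2$ of them, and we denote their sum by $2\rho$. Let $v$ be the product in $\Lambda\g$ of the $N$ positive root vectors. Every weight of $\Lambda\g$ is obtained from $2\rho$ by subtracting a sum of positive roots, and the space of weight $2\rho$ is
$$W=v\,\Lambda\h.$$
Thus $W$ has dimension $2^r$ and consists of highest weight vectors.

The form $\eta_{\mathfrak k}$ has weight zero and, since $\h$ is abelian, it has no component in $\Lambda^3\h$. Hence, in a basis made of root vectors and of elements of $\h$, each of its monomials contains a positive root vector. It follows that $QW=0$. The weight spaces are mutually orthogonal and are preserved by $Q$, so that also $Q^*W=0$. Thus $\Delta W=0$.

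Recall that $\Omega$ acts as the scalar $(\mu,\mu+2\rho)$ on an irreducible module of highest weight $\mu$. Applying \eqref{cas} to $W$ we see that $2\gamma=(2\rho,4\rho)$. Therefore on an irreducible summand of $\Lambda\g$ of highest weight $\mu$ we have
$$2\Delta=(2\rho,4\rho)-(\mu,\mu+2\rho)=(2\rho-\mu,\mu+4\rho).$$
If $\mu\ne2\rho$ this is positive, because $2\rho-\mu$ is a nonempty sum of positive roots and $\mu+4\rho$ is strictly dominant. Hence the kernel of $\Delta$ is the sum of $2^r$ copies of the irreducible module of highest weight $2\rho$. By Weyl's formula the latter has dimension
$$\prod_{\alpha>0}\frac{(3\rho,\alpha)}{(\rho,\alpha)}=3^N.$$
\end{proof}

This gives an upper bound in every dimension.

\begin{lemma}
\label{upper}
For every $n\ge1$ we have $h_0(n)\le(\frac43)^{\sqrt n}3^{n/2}$. Moreover $h_0(n)=\lambda(n)$ for $n\in\{1,2,3,4,6,8,10,14\}$.
\end{lemma}
\begin{proof}
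By Lagrange's theorem there are integers $m_1,\ldots,m_4\ge0$ such that $n=m_1^2+\ldots+m_4^2$. The Lie algebra $\mathfrak k=\mathfrak u(m_1)\oplus\ldots\oplus\mathfrak u(m_4)$ has dimension $n$ and rank $r=m_1+\ldots+m_4\le2\sqrt n$. Then \eqref{semi} and Proposition \ref{lie} give
$$h_0(n)\le2^r\,3^{(n-r)/2}=\left(\tfrac43\right)^{r/2}3^{n/2}\le\left(\tfrac43\right)^{\sqrt n}3^{n/2}.$$
For the second assertion note that $2^r3^{(n-r)/2}=\lambda(n)$ for a compact Lie algebra of dimension $n$ and rank $r\in\{1,2\}$. The Lie algebras
$$\mathfrak u(1),\ \ \mathfrak u(1)^{\oplus2},\ \ \mathfrak{su}(2),\ \ \mathfrak u(2),\ \ \mathfrak{su}(2)^{\oplus2},\ \ \mathfrak{su}(3),\ \ \mathfrak{so}(5),\ \ \mathfrak g_2$$
have rank at most $2$ and the listed dimensions. So $h_0(n)\le\lambda(n)$ for these $n$, and equality holds by Lemma \ref{euler}.
\end{proof}

\section{The case of regular local rings}
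\label{rings}

We can now prove the results on periodic resolutions.

\begin{proof}[Proof of Theorem \ref{main2}]
We use Notation \ref{nk} and we denote by $\bar\theta\in\Lambda k^n$ the reduction of $\theta$ modulo $\m$. Since $I\subseteq\m$, the differential of $P(\theta)\otimes k$ is multiplication by $\bar\theta$.

Let $D$ be a periodic resolution of $R/I$. By Proposition \ref{class}(ii) there is a morphism $P(\theta)\to D$ that induces an isomorphism in homology. Then Lemma \ref{base} and Proposition \ref{odd} give
$$\rk D\ge\dim_kH(D\otimes k)=\dim_kH(P(\theta)\otimes k)=h(\bar\theta)\ge h_p(n).$$

Assume now that $k$ is infinite. Choose $\theta\in\Lambda^3R^n$ such that $\bar\theta$ is general. By Proposition \ref{class}(i) we know that $P(\theta)$ is a periodic resolution of $R/I$. By Lemma \ref{split} it has a direct summand with the same homology and of rank $h(\bar\theta)=h_p(n)$.
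\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{main2} and Lemma \ref{euler} give \eqref{low}. If $k$ has characteristic zero, then by Theorem \ref{main2} there is a periodic resolution of $R/I$ of rank $h_0(n)$. The remaining assertions follow from Lemma \ref{upper}.
\end{proof}

\begin{remarks} (about Theorem \ref{main})
\label{fin}
\begin{itemize}
\item [(1)] Let $\mathfrak a\subset R$ be a nonzero proper radical ideal and let $\mathfrak p$ be a minimal prime of $\mathfrak a$, of height $c$. A periodic resolution of $R/\mathfrak a$ localizes to a periodic resolution of the residue field of $R_{\mathfrak p}$. Hence its rank is at least $\lambda(c)$.
\item [(2)] The bound \eqref{low} does not hold for all differential modules with nonzero homology of finite length. Let $n=4$, let $x,y,z,w$ generate $\m$ and set
$$a=(x^2,\ z^2,\ xy+zw),\qquad b=(y^2,\ -w^2,\ zw-xy).$$
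Then $a_1b_1+a_2b_2+a_3b_3=0$. Hence the sum $\partial$ of multiplication by $a$ and contraction with $b$ is a differential on $\Lambda R^3$. Its anticommutators with the coordinate contractions and multiplications are the $a_i$ and the $b_i$. So its homology is killed by an $\m$-primary ideal, and it is nonzero by Lemma \ref{base}. The rank is $8$, while $\lambda(4)=12$.
\end{itemize}
\end{remarks}

\section{The case of three-manifolds}
\label{three}

We will use a theorem of Sullivan \cite{s}: every alternating trilinear form on $\ZZ^n$ with integer values is the triple cup product on $H^1(Y,\ZZ)$ of some closed oriented three-manifold $Y$.

\begin{proof}[Proof of Theorem \ref{main3}]
If $b_1(Y)=n$, then $h(Y)=\frac12h(\mu_Y)\ge\frac12h_0(n)$ by \eqref{semi}.

Conversely let $\eta\in\Lambda^3\QQ^n$ be general. Multiplying by a nonzero integer, which does not change $h(\eta)$, we can assume that $\eta$ has integer coefficients. By Sullivan's theorem there is $Y$ with $b_1(Y)=n$ and $\mu_Y=\eta$, whence $h(Y)=\frac12h_0(n)$.

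The two bounds are given by Lemmas \ref{euler} and \ref{upper}.
\end{proof}

\end{document}
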